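\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\coend}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ba}{\mathbf{a}}
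\newcommand{\rmV}{\mathrm{V}}
\newcommand{\rmZ}{\mathrm{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\adCob}{\check{\mathrm{C}}\mathrm{ob}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\sVect}{\mathrm{Vect}_\Delta}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Teth}{\mathrm{Teth}}
\newcommand{\Dinj}{\Delta_{\mathrm{inj}}}
\newcommand{\brk}[1]{\langle #1 \rangle}

\begin{document}

\title{Derived Extended TQFTs From Non-Semisimple Modular Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate a derived 1+1+1-dimensional TQFT with every modular category, semisimple or not. It is a symmetric monoidal functor from an $(\infty,2)$-category of admissible cobordisms, which remembers diffeomorphism groups, to the Morita $(\infty,2)$-category of chain complexes. The circle is sent to the derived category, closed surfaces are sent to duals of Ext complexes, and the TQFT of De Renzi, Gainutdinov, Geer, Patureau-Mirand, and Runkel is recovered in degree zero. Surfaces need not carry marked points. An unmarked $\infty$-categorical theory and an extension to curves were both conjectured by Negron.
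\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper constructs a derived, once extended Topological Quantum Field Theory (TQFT) in dimension 3 from any \textit{modular category} $\calC$, that is, from any finite factorizable ribbon category. The theory assigns a derived category to the circle, chain complexes to surfaces, chain maps to cobordisms, and coherent systems of homotopies to families of cobordisms.

Our starting point is the main theorem of \cite{DGGPR}. It concerns a category $\adCob_\calC$ of surfaces and cobordisms decorated with $\calC$-labeled points and graphs. Cobordisms are \textit{admissible}: a component that misses the incoming boundary has to contain an edge with projective label. The theorem provides a symmetric monoidal functor $\rmV : \adCob_\calC \to \Vect_\Bbbk$ whose value on a genus $g$ surface with points labeled by $X_1,\ldots,X_r$ is the dual of $\calC(\coend^{\otimes g} \otimes X_1 \otimes \ldots \otimes X_r,\one)$, where $\coend = \int^{X} X^* \otimes X$.

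Morphisms of $\adCob_\calC$ are diffeomorphism classes. If we keep the diffeomorphisms, we get a symmetric monoidal $\infty$-category $\adCob^\infty_\calC$ with homotopy category $\adCob_\calC$. Its mapping spaces are disjoint unions of classifying spaces $B\Diff_\partial(M,T)$, where $M$ is a cobordism and $T \subset M$ is a graph. Let $\calD(\Bbbk)$ be the derived $\infty$-category of vector spaces.

\begin{theorem}\label{T:main}
For every modular category $\calC$ over an algebraically closed field $\Bbbk$, there is a symmetric monoidal functor of $\infty$-categories
\[
 \rmZ : \adCob^\infty_\calC \to \calD(\Bbbk)
\]
with the following properties.
\begin{enumerate}
\item A connected surface of genus $g$ with $r \geq 0$ positive points labeled by $X_1,\ldots,X_r$ is sent to the linear dual of
\[
 \RHom_\calC(\coend^{\otimes g} \otimes X_1 \otimes \ldots \otimes X_r,\one).
\]
\item The symmetric monoidal functor $H_0 \rmZ$ is isomorphic to $\rmV$.
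\end{enumerate}
\end{theorem}

Allowing surfaces with boundary and cobordisms with corners, we obtain a symmetric monoidal $(\infty,2)$-category $\adCob^\ext_\calC$, in which $\adCob^\infty_\calC$ appears as the endomorphisms of the empty 1-manifold. Let $\Mor_\Bbbk$ be the $(\infty,2)$-category of algebras and bimodules in $\calD(\Bbbk)$. Choose a projective generator $G$ of $\calC$ and set $A = \End_\calC(G)$, so that $\calC(G,-)$ identifies $\calC$ with finite-dimensional right $A$-modules.

\begin{theorem}\label{T:extended}
The functor $\rmZ$ extends to a symmetric monoidal functor of $(\infty,2)$-categories
\[
 \rmZ^\ext : \adCob^\ext_\calC \to \Mor_\Bbbk.
\]
It sends the circle to $A$, a disc with a positive point labeled by $X$ to the module $\calC(G,X)$, and the pair of pants to the bimodule $\calC(G,G \otimes G)$ inducing the tensor product of $\calC$. In particular, the circle category is the unbounded derived $\infty$-category of $\mathrm{Ind}(\calC)$.
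\end{theorem}

Both theorems apply, by restriction, to undecorated surfaces and to undecorated cobordisms whose components all meet the incoming boundary. These form the usual \textit{non-compact} bordism categories, extended by Lagrangians and signature defects. We also show that two features of the source are needed. If $\calC$ is not semisimple, then admissibility cannot be dropped (Proposition~\ref{P:rigidity}). Moreover, rotating the torus acts on $H_0$ as Connes' operator on Hochschild homology (Proposition~\ref{P:torus}). As a result, already for small quantum $\mathfrak{sl}_2$, the functor $\rmZ$ does not factor through the ordinary category $\adCob_\calC$.

\subsection{Previous results}

The spaces $\calC(\coend^{\otimes g},\one)$ carry Lyubashenko's projective representations of mapping class groups \cite{L95}. Lentner, Mierach, Schweigert, and Sommerh\"auser extended these to Ext groups \cite{LMSS}, and Schweigert and Woike built a homotopy coherent modular functor with values in complexes \cite{SW}. M\"uller and Woike extended the cyclic action on the Hochschild complex to the diffeomorphism group of the solid torus \cite{MW}. A 3-dimensional theory with derived state spaces was predicted on physical grounds in \cite{CDGG}. At the underived level, $\rmV$ was extended to curves by De Renzi \cite{D21,D26}, and its gluing properties were studied by Hofer and Runkel \cite{HR}.

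The closest work is due to Czenky and Negron. In \cite{CN} they extended $\rmV$ to labels in complexes, and proposed to derive it by marking surfaces with resolutions of the unit. Negron carried this out in \cite{N26}. He obtained a functor of $\infty$-categories on non-compact bordisms with labels in the bounded derived category, under the condition that every component of every surface be marked. He then removed the markings after passing to homotopy categories. In the introduction of \cite{N26} he conjectures that the unmarked theory lifts to the $\infty$-categorical level, that marked and unmarked theories fit into a single object, and that they extend down to curves.

Theorems~\ref{T:main} and \ref{T:extended} provide theories of this kind, see Remarks~\ref{R:dual} and \ref{R:labels} for the translation. They also cover the closed admissible 3-manifolds of \cite{DGGPR}. We borrow the use of resolutions as labels from \cite{CN,N26}, but no result of these papers enters our proofs. We expect that $\rmZ$ recovers Negron's functor on homotopy categories, as well as the representations of \cite{LMSS,SW}, but we do not carry out these comparisons. Neither do we treat extensions to points, or the more general modular $\infty$-categories envisaged in \cite{N26}.

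\subsection{Summary of the construction}

The argument has three steps.
\begin{enumerate}
\item In Sections~\ref{S:linear} and \ref{S:higher} we collect the properties of $\rmV$ that we need, and we define the source and the target of $\rmZ^\ext$.
\item In Section~\ref{S:tethers} we equip cobordisms with auxiliary framed arcs, called \textit{tethers}, which tie every component of every surface to the incoming boundary or to a projective edge. Admissibility says that this can be done. We prove that the ways of doing it form a contractible space.
\item In Section~\ref{S:TQFT} we label tethers with a simplicial projective resolution of $\one$ and apply $\rmV$ in each degree. This gives a strict functor on tethered cobordisms, and forgetting tethers induces weak equivalences. By contractibility, the functor descends to untethered cobordisms.
\end{enumerate}
All coherence data thus come from topology, and every algebraic verification is an equality of linear maps. Resolving a moduli space by a contractible space of auxiliary data is a method we take from Galatius and Randal-Williams \cite{GRW}, and the word tether comes from \cite{HV}. Section~\ref{S:sharp} contains Propositions~\ref{P:rigidity} and \ref{P:torus}. Two technical proofs are deferred to Appendix~\ref{A:proofs}.

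\subsection*{Conventions and notations}

The field $\Bbbk$ is algebraically closed, of any characteristic, and complexes are graded homologically. We write $\sVect$ for the category of simplicial vector spaces with the degreewise tensor product. By the Eilenberg--Zilber theorem, normalized chains define a symmetric monoidal functor $\sVect \to \calD(\Bbbk)$, which inverts weak equivalences. Manifolds are smooth and oriented, and their underlying sets lie in some fixed large set. As usual, we omit the collars used to smooth out gluings. We write $\mathrm{Fin}_*$ for the category of pointed sets $\brk{m} = \{*,1,\ldots,m\}$, and $\Dinj \subset \Delta$ for the subcategory of injections.

\section{The linear TQFT}\label{S:linear}

The following assumption holds for the rest of the paper:
\begin{quote}
$\calC$ is a modular category, $G$ is a projective generator, $A = \End_\calC(G)$.
\end{quote}
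Recall that projective objects form a tensor ideal which is closed under duals, that they coincide with injective objects, and that $G^*$ is again a projective generator. For $U$ projective, the modified trace gives a natural perfect pairing between $\calC(U,X)$ and $\calC(X,U)$ \cite[Prop.~2.1]{DGGPR}.

\subsection{Admissible cobordisms}

An object $\bS = (\Sigma,P,\lambda)$ of $\Cob_\calC$ consists of a closed surface, a finite set of framed, signed, labeled points, and a Lagrangian in $H_1(\Sigma;\mathbb{R})$. A morphism is the diffeomorphism class of a triple $\bM = (M,T,w)$, where $M$ is a cobordism, $T \subset M$ is a bichrome graph, and $w \in \mathbb{Z}$ is the signature defect. We regard $T$ as a union of bands and coupons. Its blue part is an ordinary $\calC$-labeled ribbon graph, and the nature of its red part will play no role. Under composition, defects add up to a Maslov index \cite[Sec.~4.3]{DGGPR}. The subcategory $\adCob_\calC$ is defined by the admissibility condition of the introduction.

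The symmetric monoidal functor $\rmV$ of \cite[Thm.~4.12]{DGGPR} has the following properties.
\begin{itemize}
\item[(V1)] The map $\rmV(\bM)$ is unchanged if, inside a ball, a blue graph is replaced by a linear combination of blue graphs with the same Reshetikhin--Turaev evaluation, provided that admissibility is ensured by the part of $T$ outside the ball.
\item[(V2)] If $M$ is a connected cobordism from $\varnothing$ to $\Sigma$, then $\rmV(\bS)$ is spanned by the vectors defined by admissible blue graphs in $M$.
\item[(V3)] If $\Sigma$ is connected of genus $g$, then
\[
 \rmV(\bS) \cong \calC(\coend^{\otimes g} \otimes X_1 \otimes \ldots \otimes X_r,\one)^*,
\]
where $X_i$ is the label of the $i$th point, dualized if the point is negative. The isomorphism is natural in the $X_i$.
\end{itemize}
Properties (V1) and (V2) follow from \cite[Lem.~4.5 \& Prop.~4.11]{DGGPR}. For (V1) with non-empty source, precompose with a cobordism from $\varnothing$. Property (V3) is \cite[Lem.~4.1, Lem.~4.14 \& Prop.~4.17]{DGGPR}, after fusing all points into one. Here morphisms between labels act through cylinders with coupons, which is functorial by (V1). Naturality holds because the isomorphism is dual to the map $\Psi'$ of \cite[Sec.~4.7]{DGGPR}, which places a morphism on a coupon in a handlebody.

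A point labeled by $\one$ can be erased. A diffeomorphism preserving the decorations acts on $\rmV$ through its mapping cylinder, with defect zero. Changing $\lambda$ changes $\rmV(\bS)$ by a natural isomorphism.

\subsection{Projectivity and gluing}

\begin{lemma}\label{L:ball}
If $\Sigma$ is a sphere and some $X_i$ is projective, then placing a coupon in the 3-ball defines an isomorphism $\calC(\one,X_1 \otimes \ldots \otimes X_r) \to \rmV(\bS)$.
\end{lemma}

\begin{proof}
The map is onto by (V2) and (V1). The dimensions agree by (V3) and the modified trace pairing.
\end{proof}

The algebra $A$ acts on $\rmV(\bS)$ on the left at each positive point labeled by $G$, and on the right at each negative one. For an $A$-bimodule $E$ we write $\HH_0(E) = E/[A,E]$.

\begin{lemma}\label{L:gluing}
Let $\bS$ have a set of distinguished points labeled by $G$, and suppose that every component of $\Sigma$ contains a further point with projective label.
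\begin{enumerate}
\item $\rmV(\bS)$ is projective over the tensor product of the copies of $A$ and $A^\op$ acting at the distinguished points.
\item Let $x$ be a negative and $y$ a positive distinguished point. Let $\bH : \bS \to \bS^\#$ be the trace of attaching a 1-handle at $x$ and $y$, with their $G$-labeled edges joined along its core. Then $\rmV(\bH)$ induces an isomorphism
\[
 \HH_0(\rmV(\bS)) \cong \rmV(\bS^\#)
\]
for the bimodule structure given by $y$ and $x$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{A:gluing}. Compare with the gluing results of \cite{HR}.

\section{Higher categories of cobordisms and bimodules}\label{S:higher}

\subsection{Cobordisms with corners}\label{S:corners}

Let $I$ and $I'$ be finite sets. A \textit{surface from $I$ to $I'$} is a triple $\bS = (\Sigma,P,\lambda)$, where $\Sigma$ is a compact surface with boundary parametrized by $\overline{I \times S^1} \sqcup (I' \times S^1)$, and $P$ is a set of framed, signed, labeled interior points. Let $\hat\Sigma$ be obtained by capping the boundary with discs. The last entry $\lambda$ is a Lagrangian in $H_1(\hat\Sigma;\mathbb{R})$. We label the centers of the discs by $G$, with positive sign for $I$ and negative sign for $I'$, and frame them towards $1 \in S^1$. This gives an object $\hat\bS$ of $\adCob_\calC$.

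A \textit{cobordism with corners} between two such surfaces $\bS$ and $\bS'$ is a triple $\bM = (M,T,w)$. The boundary of $M$ consists of $\Sigma$, $\Sigma'$, and two \textit{walls}, disjoint from $T$. The walls are equipped with maps to $I \times S^1$ and $I' \times S^1$, which are interval bundles and extend the parametrizations of $\partial\Sigma$ and $\partial\Sigma'$. We call $\bM$ \textit{admissible} if every component of $M$ that misses $\Sigma$ contains a projective edge. Filling the walls with solid cylinders, whose axes are labeled by $G$, then gives a morphism $\hat\bM : \hat\bS \to \hat\bS'$ of $\adCob_\calC$. We define vertical composition so that $\bM \mapsto \hat\bM$ preserves it.

For horizontal composition, let $\bS_1$ go from $I_0$ to $I_1$ and $\bS_2$ from $I_1$ to $I_2$, and let $\Sigma_{12}$ be the result of gluing them. Attaching 1-handles to the caps indexed by $I_1$, as in Lemma~\ref{L:gluing}, gives a cobordism from $\hat\Sigma_1 \sqcup \hat\Sigma_2$ to $\hat\Sigma_{12}$. We equip $\hat\Sigma_{12}$ with the push-forward of $\lambda_1 \oplus \lambda_2$, and the cobordism with defect zero. This defines $\bS_{12}$ and a morphism
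\[
 \bH : \hat\bS_1 \sqcup \hat\bS_2 \to \hat\bS_{12}.
\]

\begin{lemma}\label{L:horizontal}
Let $\bM_{12}$ be obtained by gluing $\bM_1 : \bS_1 \to \bS_1'$ and $\bM_2 : \bS_2 \to \bS_2'$ along a wall. There is a unique defect on $\bM_{12}$ for which
\begin{equation}\label{E:interchange}
 \hat\bM_{12} \circ \bH = \bH' \circ (\hat\bM_1 \sqcup \hat\bM_2)
\end{equation}
in $\adCob_\calC$. The morphisms $\bH$ are associative. Horizontal composition is associative, and it commutes with vertical composition and with disjoint union.
\end{lemma}

The proof is in Appendix~\ref{A:horizontal}.

\subsection{Grids}\label{S:grids}

For $l,n \geq 1$, an \textit{$(l,n)$-grid} is a 3-manifold with corners containing a graph, cut by surfaces $\Sigma^0,\ldots,\Sigma^n$ and walls $W_0,\ldots,W_l$ into an array of admissible cobordisms with corners, with $l$ columns and $n$ rows. Each piece carries its own Lagrangians and defect, and the Lagrangians of adjacent rows match. We write $I_j$ for the finite set attached to $W_j$. An $(l,0)$-grid is a decorated surface cut along parametrized circles into $l$ composable pieces, and a $(0,n)$-grid is a finite set. A \textit{chain} is a $(1,n)$-grid with $I_0 = I_1 = \varnothing$, that is, a sequence of composable cobordisms between closed surfaces.

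An isomorphism of grids is a diffeomorphism which preserves cuts and decorations and covers bijections of the sets $I_j$. Let $\calG_{m,l,n}$ be the groupoid of $m$-tuples of pairwise disjoint $(l,n)$-grids, with the $C^\infty$ topology on its sets of morphisms. Forgetting an inner cut composes the adjacent pieces, and forgetting an outer cut deletes a row or a column. Maps in $\mathrm{Fin}_*$ act by taking unions. By Lemma~\ref{L:horizontal}, this makes $\calG$ a functor on $\mathrm{Fin}_* \times \Dinj^\op \times \Dinj^\op$.

To produce identities we use the following result. A \textit{non-unital category object} in an $\infty$-category with finite limits is a semi-simplicial object $X$ satisfying the Segal condition. A \textit{quasi-unit} is a map $X_0 \to X_1$ over $X_0 \times X_0$ such that composition with it, on either side, is equivalent to the identity of $X_1$. By \cite[Thm.~1.1 \& Sec.~4]{Ha21}, forgetting degeneracies identifies category objects with the subcategory of non-unital category objects admitting a quasi-unit, and of maps preserving quasi-units up to equivalence.

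The classifying spaces $B\calG_{m,l,n}$ have the standard properties of bordism categories, compare \cite{CS}. First, $B\calG_{m,l,n} \simeq (B\calG_{1,l,n})^m$. Next, the Segal condition holds in $l$ and in $n$. Indeed, restricting diffeomorphisms to a cut is a fibration, and both the collars of a cut and the trivializations of a wall over $I_j \times S^1$ form contractible spaces. Finally, absorbing collars shows that the cylinders $\Sigma \times [0,1]$ are quasi-units in the direction $n$, and that the annuli $I \times S^1 \times [0,1]$ are quasi-units in the direction $l$.

Applying \cite{Ha21} in the direction $n$, we obtain $\infty$-categories $\calB_{m,l}$, where $\calB_{1,0}$ is the groupoid of finite sets. Passing from Segal spaces to $\infty$-categories preserves finite products, hence also fiber products over an $\infty$-groupoid. So $l \mapsto \calB_{m,l}$ still satisfies the Segal condition, and we can apply \cite{Ha21} a second time.

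\begin{definition}
We write $\adCob^\ext_\calC$ for the resulting symmetric monoidal $(\infty,2)$-category, and $\adCob^\infty_\calC$ for the symmetric monoidal $\infty$-category obtained by using chains only.
\end{definition}

The mapping spaces of $\adCob^\infty_\calC$ are the homotopy fibers of the source and target map on chains of length one. They are the spaces described in the introduction.

\subsection{Bimodules}\label{S:Morita}

For a symmetric monoidal $\infty$-category $\calA$, let $\calA\brk{m} \simeq \calA^m$ denote the associated functor on $\mathrm{Fin}_*$. If $\calA$ is an ordinary category, we use Segal's strict model \cite{S74}. Its objects are families $(E^J)_{J \subset \{1,\ldots,m\}}$ with coherent isomorphisms $\Bbbk \cong E^\varnothing$, where $\Bbbk$ stands for the unit, and $E^J \otimes E^K \cong E^{J \cup K}$ for $J \cap K = \varnothing$.

Following \cite[Sec.~4]{Ha17}, let $\Alg_l(\calA)$ be the $\infty$-category of $\Delta^\op_{/[l]}$-algebras in $\calA$. An object consists of algebras $E_{ii}$ for $0 \leq i \leq l$, of $(E_{ii},E_{jj})$-bimodules $E_{ij}$ for $i<j$, and of balanced bimodule maps $E_{ij} \otimes E_{jk} \to E_{ik}$ which are coherently associative. For ordinary $\calA$ this is the ordinary category of such data. The $\infty$-category $\Alg_l(\calA)$ is symmetric monoidal under the termwise tensor product, naturally in $l$ and in $\calA$.

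An object of $\Alg_l(\calD(\Bbbk))$ is \textit{composite} if all maps
\[
 E_{ij} \otimes^{\mathbb{L}}_{E_{jj}} E_{jk} \to E_{ik}
\]
are equivalences. Composite objects form a symmetric monoidal category object in $\infty$-categories \cite{Ha17}. Keeping only equivalences between algebras gives $\Mor_\Bbbk$.

\section{Tethers}\label{S:tethers}

\subsection{Spaces of tethers}

Let $\bM$ be an $(l,n)$-grid with $l \geq 1$, with underlying manifold $M$ and graph $T$.

\begin{definition}
A \textit{tether} is a compact framed oriented arc in $M$, disjoint from the walls, which satisfies the following conditions.
\begin{enumerate}
\item It starts on $\Sigma^0$ or at a \textit{foot}. A foot is a point on the left side of a projective edge of $T$, away from coupons and from the $\Sigma^h$, at which the arc leaves the band tangentially to its plane and with matching framing.
\item It ends on some $\Sigma^h$. It meets each of $\Sigma^0,\ldots,\Sigma^n$ at most once, transversely and in the upward direction.
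\item It meets $T$ only at its foot, if it has one.
\end{enumerate}
A single framed point of $\Sigma^0$, away from the labeled points and the walls, also counts as a tether. A \textit{system} is a finite set of disjoint tethers which meets every component of every piece into which the walls cut the surfaces $\Sigma^h$.
\end{definition}

Let $\Teth_p(\bM)$ be the space of $(p+1)$-tuples of pairwise disjoint systems, with the $C^\infty$ topology. Omitting entries makes $\Teth_\bullet(\bM)$ a semi-simplicial space. For $l=0$ we let $\Teth_p(\bM)$ be a point. For an $m$-tuple of grids we use tethers in their union.

Systems restrict to the faces of a grid. We intersect each tether with the remaining rows and columns, and we discard what comes after the last remaining surface $\Sigma^h$ it meets. A tether that meets none is discarded altogether. These restriction maps are continuous and strictly functorial.

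\begin{lemma}\label{L:contractible}
The realization of $\Teth_\bullet(\bM)$ is weakly contractible.
\end{lemma}

\begin{proof}
We use the case of \cite[Thm.~6.2]{GRW} in which the base is a point. Let $X_0$ be a non-empty space, let $X_1 \subset X_0 \times X_0$ be open, and let $X_p$ consist of the tuples with $(x_i,x_j) \in X_1$ for all $i<j$. Suppose that for any $x_1,\ldots,x_k \in X_0$ there is an $x$ with $(x_i,x) \in X_1$ for all $i$. Then the realization of $X_\bullet$ is weakly contractible.

Disjointness of systems is an open condition. To see that systems exist, consider a component of a piece of $\Sigma^h$ with $h \geq 1$. By admissibility, the component of the cobordism just below it contains a projective edge or meets $\Sigma^{h-1}$. It remains connected when $T$ is removed. Working downwards, we therefore find a tether ending on the given component. Do this for all components, and add a framed point on each component of each piece of $\Sigma^0$. A generic perturbation makes these tethers disjoint, because it separates arcs in a 3-manifold, points on a surface, and feet on the side of a band. For the same reason, a generic perturbation of a system is disjoint from any given finite collection of systems.
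\end{proof}

\subsection{Tethered grids}

We now encode families by ordinary categories. Let $\calG^\Delta_{m,l,n}$ have as objects the pairs $(\bM,r)$, with $\bM$ in $\calG_{m,l,n}$ and $r \geq 0$. A morphism $(\bM,r) \to (\bM',r')$ consists of a map $\alpha : [r'] \to [r]$ in $\Delta$ and a continuous map $\varphi : \Delta^{r'} \to \calG_{m,l,n}(\bM,\bM')$. This is the Grothendieck construction of the singular simplicial groupoid of $\calG_{m,l,n}$.

Let $\calX_{m,l,n}$ have as objects the quadruples $(\bM,r,p,\ba)$, where $\ba : \Delta^r \to \Teth_p(\bM)$ is continuous. A morphism to $(\bM',r',p',\ba')$ consists of a pair $(\alpha,\varphi)$ as above and of a map $\beta : [p'] \to [p]$ in $\Dinj$ such that
\[
 \ba'(t) = \varphi(t)\big(\beta^* \ba(\alpha_* t)\big) \qquad \text{for all } t \in \Delta^{r'}.
\]
Both categories are strictly functorial in $(m,l,n)$.

\begin{proposition}\label{P:descent}
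There are equivalences
\[
 B\calX_{m,l,n} \to B\calG^\Delta_{m,l,n} \simeq B\calG_{m,l,n},
\]
natural in $(m,l,n)$, the first of which forgets the tethers.
\end{proposition}

\begin{proof}
By Thomason's theorem \cite{Th79}, the classifying space of a Grothendieck construction is the corresponding homotopy colimit. This gives the second equivalence. The category $\calX_{m,l,n}$ is the Grothendieck construction, over $(r,p)$, of the action groupoids of singular $r$-simplices of $\calG_{m,l,n}$ on singular $r$-simplices of $\Teth_p$. Taking the homotopy colimit first in $r$ and then in $p$, we find that $B\calX_{m,l,n}$ is the disjoint union, over isomorphism classes of $\bM$, of the homotopy quotients of the realization of $\Teth_\bullet(\bM)$ by $\mathrm{Aut}(\bM)$. Now apply Lemma~\ref{L:contractible}.
\end{proof}

\section{Derived TQFTs}\label{S:TQFT}

We fix the following data.
\begin{enumerate}
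\item A simplicial projective resolution $R_\bullet$ of $\one$, with augmentations $\epsilon_q : R_q \to \one$. It is obtained from a projective resolution by the Dold--Kan correspondence.
\item For each projective object $Q$, a section $s_Q : Q \to R_0 \otimes Q$ of the epimorphism $\epsilon_0 \otimes \id_Q$. Composing with degeneracies gives morphisms $s_{Q,q} : Q \to R_q \otimes Q$.
\end{enumerate}
For every simplicial operator $\gamma^* : R_q \to R_{q'}$ we have
\begin{equation}\label{E:relations}
 \epsilon_{q'} \circ \gamma^* = \epsilon_q, \qquad
 (\gamma^* \otimes \id_Q) \circ s_{Q,q} = s_{Q,q'}, \qquad
 (\epsilon_q \otimes \id_Q) \circ s_{Q,q} = \id_Q.
\end{equation}

\subsection{Resolved state spaces}

Let $\bS$ be an object of $\adCob_\calC$, and let $S \subset \Sigma \smallsetminus P$ be a finite set of framed points. We define a simplicial vector space $F(\bS,S)$. In degree $q$ it is the value of $\rmV$ on $\bS$ with the points of $S$ added, all positive and labeled by $R_q$. Simplicial operators act at all points of $S$ at once. For $S' \subset S$, applying $\epsilon_q$ at the points of $S \smallsetminus S'$ defines a \textit{forgetful map} $F(\bS,S) \to F(\bS,S')$. Note that $F(\bS,\varnothing)$ is constant with value $\rmV(\bS)$.

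\begin{lemma}\label{L:states}
Suppose that $S$ meets every component of $\Sigma$.
\begin{enumerate}
\item If $\Sigma$ is connected, then $F(\bS,S)$ represents the dual of $\RHom_\calC(U,\one)$, where $U = \coend^{\otimes g} \otimes X_1 \otimes \ldots \otimes X_r$ is as in \textup{(V3)}.
\item The forgetful map induces an isomorphism $\pi_0 F(\bS,S) \cong \rmV(\bS)$.
\item If $S' \subset S$ also meets every component, then $F(\bS,S) \to F(\bS,S')$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
By monoidality and the K\"unneth theorem, we may assume $\Sigma$ is connected. Then (V3) gives $F(\bS,S) \cong \calC(U \otimes R_\bullet^{\otimes S},\one)^*$, compatibly with forgetful maps. The tensor product of $\calC$ is exact and $S$ is non-empty. So, by Eilenberg--Zilber, $U \otimes R_\bullet^{\otimes S}$ is a simplicial projective resolution of $U$. This proves (i), and (ii) follows because $\calC(-,\one)^*$ is right exact. The map in (iii) is induced by a map of projective resolutions lifting $\id_U$, which is a chain homotopy equivalence.
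\end{proof}

\subsection{Closed surfaces}\label{S:closed}

Let $\bM$ be a chain, with surfaces $\bS^0,\ldots,\bS^n$ and cobordisms $\bM^1,\ldots,\bM^n$. Let $\ba$ be a system, and set $S^h = \ba \cap \Sigma^h$. For each $q$, we enlarge the graph of $\bM^h$ as follows.
\begin{itemize}
\item The portions of tethers running through $M^h$ become edges labeled by $R_q$.
\item Each foot on an edge labeled by $Q$ becomes a coupon labeled by $s_{Q,q}$.
\item Each tether ending on $\Sigma^{h-1}$ is continued a little way into $M^h$, where it stops at a coupon labeled by $\epsilon_q$.
\end{itemize}
The result is still admissible, and applying $\rmV$ gives a linear map
\begin{equation}\label{E:map}
 F(\bS^{h-1},S^{h-1})_q \to F(\bS^h,S^h)_q.
\end{equation}

\begin{lemma}\label{L:functor}
The maps \eqref{E:map} are simplicial, so they define a functor $F(\bM,\ba) : [n] \to \sVect$. It has the following properties.
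\begin{enumerate}
\item It is compatible with restriction to the faces of $\bM$.
\item If $\ba' \subset \ba$ is a system or is empty, then the forgetful maps define a natural transformation $F(\bM,\ba) \to F(\bM,\ba')$.
\item An isomorphism of chains $\varphi$ induces an isomorphism $F(\varphi)$ from $F(\bM,\ba)$ to $F(\varphi\bM,\varphi\ba)$. A path of systems induces a transport isomorphism, which depends only on its homotopy class. These isomorphisms are functorial, and compatible with each other and with \textup{(i)} and \textup{(ii)}. For a path of isomorphisms $\varphi_t : \bM \to \bM'$, transport along $\varphi_t \ba$ equals $F(\varphi_1) F(\varphi_0)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every use of (V1) below takes place in a small ball which either misses $T$ or surrounds a foot. In the second case the projective edge continues outside the ball, so the proviso of (V1) is always met.

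Apply a simplicial operator $\gamma^*$ after \eqref{E:map}, and slide its coupons down the tethers. Each of them either reaches $\Sigma^{h-1}$ or is absorbed at a foot, by the second relation in \eqref{E:relations}. On the short edges ending at $\epsilon_q$, the first relation produces the remaining coupons $\gamma^*$. So \eqref{E:map} is simplicial.

Next, observe that an edge ending at a coupon $\epsilon_q$ can be \textit{retracted}. It can be shortened at will by an isotopy, and if it is shortened all the way to a foot then it disappears, by the third relation in \eqref{E:relations}. Part (i) is clear for outer faces. If $\Sigma^h$ is forgotten, the composite of the two adjacent maps is the value of $\rmV$ on $\bM^{h+1} \circ \bM^h$, in which the tethers that ended on $\Sigma^h$ now stop at $\epsilon_q$. Retract them to a collar of $\Sigma^{h-1}$ or to their feet. This gives exactly the graph defined by the restricted system. Retracting the tethers of $\ba \smallsetminus \ba'$ proves (ii).

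For (iii), we let $\varphi$ act through the mapping cylinders of its restrictions to the $\Sigma^h$. A path of systems traces a framed braid in each $\Sigma^h \times [0,1]$, and we define transport by applying $\rmV$ to these braids, labeled by $R_q$. The two composites in each naturality square are the same cobordism with isotopic graphs. Homotopic paths give isotopic braids. Compatibility with forgetful maps is again retraction, and the other compatibilities are immediate. The last claim follows from the diffeomorphism $(x,t) \mapsto (\varphi_t(x),t)$ of cylinders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\calX_{m,n} \subset \calX_{m,1,n}$ and $\calG_{m,n} \subset \calG_{m,1,n}$ be the full subcategories on chains. They are unions of components, so Proposition~\ref{P:descent} applies to them.

For $(\bM,r,p,\ba)$ in $\calX_{1,n}$, evaluate $\ba$ at the initial vertex $v_0$ of $\Delta^r$, take the union of the resulting $p+1$ systems, and apply $F$. To a morphism $(\alpha,\varphi,\beta)$ we assign the composite of three maps: transport along the image under $\ba$ of the segment from $v_0$ to $\alpha_* v_0$, the forgetful map determined by $\beta$, and $F(\varphi(v_0))$. This respects composition by Lemma~\ref{L:functor}(iii), since $\Delta^r$ is simply connected and a path $\varphi_t \ba_t$ is homotopic to $\varphi_0 \ba_t$ followed by $\varphi_t \ba_1$.

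For an $m$-tuple of chains and $J \subset \{1,\ldots,m\}$, we apply this to the union of the chains indexed by $J$. The monoidal structure of $\rmV$, used in each degree $q$, provides the isomorphisms required in Segal's model. We obtain functors
\[
 F : \calX_{m,n} \to \Fun([n],\sVect\brk{m}),
\]
which are strictly natural in $m$ by construction, and in $n$ by Lemma~\ref{L:functor}(i).

By Lemma~\ref{L:states}(iii), every morphism is sent to an objectwise weak equivalence. After passing to $\calD(\Bbbk)$, the functor $F$ therefore lands in an $\infty$-groupoid, and factors through the classifying space of its source. Proposition~\ref{P:descent} now gives maps
\[
 B\calG_{m,n} \xleftarrow{\ \simeq\ } B\calX_{m,n} \longrightarrow \Map([n],\calD(\Bbbk)\brk{m}),
\]
natural on $\mathrm{Fin}_* \times \Dinj^\op$. The quasi-unit lifts to a functor $\calX_{m,0} \to \calX_{m,1}$, which equips $\Sigma \times [0,1]$ with the tethers $S \times [0,1]$, and $F$ sends these tethered cylinders to identities. So our maps preserve quasi-units. By \cite{Ha21} they define a symmetric monoidal functor $\rmZ : \adCob^\infty_\calC \to \calD(\Bbbk)$.

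Property (i) is Lemma~\ref{L:states}(i). By Lemmas~\ref{L:states}(ii) and \ref{L:functor}, forgetting all tethers is a natural isomorphism between $\pi_0 F$ and the functor on $\calX_{m,n}$ induced by $\rmV$, compatibly with $m$ and $n$. This proves property (ii).
\end{proof}

\subsection{Surfaces with boundary}

\begin{proof}[Proof of Theorem~\ref{T:extended}]
Let $\bM$ be an $(l,n)$-grid with a system $\ba$. For $i<j$, compose the columns between $W_i$ and $W_j$ and fill in these two walls. This gives a chain $\hat\bM_{ij}$, and the tethers in those columns form a system $\ba_{ij}$ in it. We define functors $[n] \to \sVect$ by
\[
 E_{ii} = A^{\otimes I_i}, \qquad E_{ij} = F(\hat\bM_{ij},\ba_{ij}),
\]
the first one being constant. The $G$-labeled points in the caps make $E_{ij}$ an $(E_{ii},E_{jj})$-bimodule. The maps \eqref{E:map} are bimodule maps, since coupons slide along the axes of the filled walls.

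To define $E_{ij} \otimes E_{jk} \to E_{ik}$, apply $\rmV$ to the handle cobordisms $\bH$ of Section~\ref{S:corners}, adding a vertical edge labeled by $R_q$ at each point of $S^h$. These are simplicial bimodule maps, and they are balanced because coupons slide over the handles. They are associative by Lemma~\ref{L:horizontal}. They commute with the maps \eqref{E:map} by \eqref{E:interchange}, which remains true with tethers because tethers avoid the walls. For the same reason they commute with forgetful maps and transport. They commute with isomorphisms of grids, since these extend over caps and handles.

The construction in the proof of Theorem~\ref{T:main} therefore gives functors
\[
 F : \calX_{m,l,n} \to \Fun\big([n],\Alg_l(\sVect)\brk{m}\big)
\]
which send all morphisms to termwise weak equivalences. They are strictly natural in $l$ as well, since $E_{ij}$ depends only on the composite of the columns between $W_i$ and $W_j$. Exactly as before, Proposition~\ref{P:descent} and \cite{Ha21} produce functors
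\[
 \calB_{m,l} \to \Alg_l(\calD(\Bbbk))\brk{m},
\]
natural on $\mathrm{Fin}_* \times \Dinj^\op$. It remains to check that they take composite values and preserve the quasi-units in the direction $l$. For both, it is enough to consider $m=1$.

Fix a surface $\Sigma^h$, indices $i<j<k$, and a degree $q$. Every component of every capped surface contains a point of $S^h$, whose label $R_q$ is projective. By Lemma~\ref{L:gluing}(i), $(E_{ij})_q$ is projective over $E_{jj}$. By Lemma~\ref{L:gluing}(ii), applied to one circle of $I_j$ at a time,
\[
 (E_{ij})_q \otimes_{E_{jj}} (E_{jk})_q \cong (E_{ik})_q.
\]
Thus the bar construction on $(E_{ij})_q$, $E_{jj}$, and $(E_{jk})_q$ is a resolution of $(E_{ik})_q$ for every $q$. Realizing in $q$ gives $E_{ij} \otimes^{\mathbb{L}}_{E_{jj}} E_{jk} \simeq E_{ik}$, as required.

A capped annulus is a sphere with two points of opposite signs labeled by $G$. Since $G \otimes G^*$ is projective, Lemma~\ref{L:states} shows that the value of the annuli $I \times S^1 \times [0,1]$ is concentrated in degree zero, where it is given by $\rmV$. By Lemma~\ref{L:ball} it is the bimodule $\calC(\one,G \otimes G^*)^{\otimes I} \cong A^{\otimes I}$, naturally with respect to bijections of $I$. Algebras and bimodules concentrated in degree zero form an ordinary category, so no further coherence is needed, and quasi-units are preserved. A second application of \cite{Ha21} gives $\rmZ^\ext$.

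On chains, the construction is that of Section~\ref{S:closed}, so $\rmZ^\ext$ extends $\rmZ$. The values on the disc and on the pair of pants follow from Lemmas~\ref{L:states} and \ref{L:ball}, just as for the annulus.
\end{proof}

\begin{remark}\label{R:dual}
The values of $\rmZ$ are concentrated in non-negative degrees and have finite-dimensional homology in each degree. Linear duality is symmetric monoidal on such complexes. Hence $\rmZ^*$ is a symmetric monoidal functor on $(\adCob^\infty_\calC)^\op$. On undecorated manifolds, it is a theory for cobordisms whose components meet the \textit{outgoing} boundary, with state spaces $\RHom_\calC(\coend^{\otimes g},\one)$. These are the conventions of \cite{N26}.
\end{remark}

\begin{remark}\label{R:labels}
An object of the unbounded derived category of $\mathrm{Ind}(\calC)$ is a 1-morphism from $\Bbbk$ to $A$ in $\Mor_\Bbbk$. It can therefore be inserted, functorially, at any incoming boundary circle. For $X \in \calC$ this amounts to gluing in a disc with a point labeled by $X$. In this sense $\rmZ^\ext$ contains both the unmarked theory and a theory with derived labels.
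\end{remark}

\section{Admissibility and diffeomorphisms}\label{S:sharp}

\subsection{Non-admissible cobordisms}

Every morphism of $\Cob_\calC$ is obtained from an admissible one by filling some incoming spheres with empty 3-balls. The next statement thus says that the ball $\varnothing \to S^2$ cannot be added to our source.

\begin{proposition}\label{P:rigidity}
If $\calC$ is not semisimple, then $H_*\rmZ$ does not extend to a symmetric monoidal functor from $\Cob_\calC$ to graded vector spaces.
\end{proposition}

\begin{proof}
The category $\Cob_\calC$ is rigid and has the same objects as $\adCob_\calC$. If an extension existed, then both $H_*\rmZ(\bS)$ and its dual would be concentrated in non-negative degrees, so $H_1\rmZ(\bS)$ would vanish for all $\bS$. Taking a sphere with one point, we would get $\Ext^1_\calC(X,\one) = 0$ for all $X$. Then $\one$ would be injective, hence projective, and $\calC$ would be semisimple.
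\end{proof}

\subsection{Rotations of the torus}

Let $\bT$ be the undecorated boundary of $D^2 \times S^1$, with Lagrangian spanned by the meridian. For $f \in A$, let $\bN_f : \varnothing \to \bT$ be the solid torus whose core is labeled by $G$ and carries a single coupon $f$. For projective $X$, set
\[
 K(X) = \HH_0\big(\calC(G,X \otimes G)\big).
\]
By Lemmas~\ref{L:ball} and \ref{L:gluing}(ii), $K(X)$ is the value of $\rmV$ on $\bT$ with one point labeled by $X$. The class of a morphism corresponds to a coupon on the core, from which an $X$-labeled edge runs radially to the boundary. By Lemma~\ref{L:gluing}(i), $\calC(G,R_\bullet \otimes G)$ is a projective bimodule resolution of $A$. Therefore
\[
 H_*\rmZ(\bT) \cong \pi_* K(R_\bullet) \cong \HH_*(A,A),
\]
and $\bN_f$ defines the class $[f]$ in degree zero.

Rotating the factor $S^1$ gives a loop in $\Diff(\bT)$, and so a loop in $\Map(\bT,\bT)$ based at the identity. Its image under $\rmZ$ is an operator $B$ of degree one on $H_*\rmZ(\bT)$. The following result is in line with the handlebody action of \cite{MW}.

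\begin{proposition}\label{P:torus}
Up to a sign, $B[f]$ is the class of the Hochschild cycle $1 \otimes f$.
\end{proposition}

\begin{proof}
The class $B[f]$ is the image under $\rmZ$ of a loop in $\Map(\varnothing,\bT)$ based at $\bN_f$. This loop is given by the diffeomorphism $\varphi$ of $\bN_f$ which fixes the boundary and twists a collar once along $S^1$. We lift it to tethered chains.

Consider the annulus $[0,1] \times S^1$ running from the core to the boundary. We may assume that it continues the left side of the core. In this annulus, choose short tethers $a$, $a'$, and $b$, so that along the core we meet, in this order, the foot of $b$, the coupon $f$, the foot of $a$, and the foot of $a'$. Let $a$ and $b$ end at the same point $x$, and let $a'$ be disjoint from both and end at a nearby point $x'$. Sliding the foot of $b$ around the core, without crossing the coupon, shows that $b$ is isotopic to $\varphi^{\pm 1}(a)$ relative to $x$. Up to orientation, our loop lifts to the zigzag
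\[
 a \leftarrow (a,a') \to a' \leftarrow (b,a') \to b \sim \varphi^{\pm 1}(a) \cong a.
\]
On the boundary, this zigzag stays in the contractible diagram $x \leftarrow (x,x') \to x'$ lying over $\bT$. The homotopy pushout of
\[
 K(R_\bullet) \leftarrow K(R_\bullet \otimes R_\bullet) \to K(R_\bullet)
\]
therefore computes $\rmZ(\bT)$. Each element of $K(R_0 \otimes R_0)$ defines a path in this homotopy pushout. The loop is the path defined by $(a,a')$ followed by the reverse of the path defined by $(b,a')$. Writing $s = s_G$, it is represented in the mapping cone by
\[
 y = [(\id \otimes s) \circ u] \in K(R_0 \otimes R_0), \qquad u = s \circ f - (\id \otimes f) \circ s.
\]

Since $(\epsilon_0 \otimes \id) \circ u = 0$, there is an $h \in \calC(G,R_1 \otimes G)$ with $(d_0 - d_1)h = u$. Subtracting the degenerate element $s_{G,1} \circ (\epsilon_1 \otimes \id) \circ h$, we may assume that $(\epsilon_1 \otimes \id) \circ h = 0$. Then $[(\id \otimes s_{G,1}) \circ h] \in K(R_1 \otimes R_1)$ has boundary $y$, and its two images in $K(R_1)$ are $[h]$ and $0$. Hence $B[f] = \pm [h]$ in $\pi_1 K(R_\bullet)$.

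Finally, take a map from the bar resolution of $A$ to $\calC(G,R_\bullet \otimes G)$ which sends $1 \otimes 1$ to $s$. It sends the boundary $f \otimes 1 - 1 \otimes f$ of $1 \otimes f \otimes 1$ to $-u$. So it sends $1 \otimes f \otimes 1$ to $-h$ modulo boundaries, which proves the claim.
\end{proof}

\begin{corollary}
Suppose that $\Bbbk$ has characteristic zero, and that $A$ admits a non-negative grading with $A_{>0} \neq 0$. Then $B \neq 0$. In particular, even on undecorated manifolds, $\rmZ$ does not factor through the homotopy category of its source.
\end{corollary}

\begin{proof}
The modified trace $\mathrm{t}$ is a non-degenerate symmetric form on $A$, so it is non-zero on the ideal $A_{>0}$. Choose $f$ homogeneous of degree $d>0$ with $\mathrm{t}(f) \neq 0$, and let $D$ be the Euler derivation of the grading. The functional $f_0 \otimes f_1 \mapsto \mathrm{t}(f_0 D(f_1))$ vanishes on Hochschild boundaries, and takes the value $d\,\mathrm{t}(f) \neq 0$ on $1 \otimes f$. A functor factoring through an ordinary category would send every loop in $\Map(\bT,\bT)$ to zero.
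\end{proof}

This applies to small quantum $\mathfrak{sl}_2$ at a root of unity of odd order. The basic algebras of its non-semisimple blocks are path algebras modulo quadratic relations \cite{X97}, so they are graded by path length.

\appendix

\section{Proofs}\label{A:proofs}

\subsection{Proof of results from Section~\ref{S:linear}}\label{A:gluing}

\begin{proof}[Proof of Lemma~\ref{L:gluing}]
For (i), we may assume by monoidality that $\Sigma$ is connected. Let $Y_1,\ldots,Y_k \in \{G,G^*\}$ correspond to the distinguished points, and set
\[
 Y = Y_1 \otimes \ldots \otimes Y_k, \qquad
 A' = \End(Y_1) \otimes \ldots \otimes \End(Y_k).
\]
By (V3) and the braiding, $\rmV(\bS)^* \cong \calC(Y,U^*)$ as right $A'$-modules, where $U$ is the tensor product of $\coend^{\otimes g}$ with the other labels. By hypothesis $U$ is projective, so $U^*$ is injective. For a finite-dimensional right $A'$-module $N$ we have
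\[
 \mathrm{Hom}_{A'}\big(N,\calC(Y,U^*)\big) \cong \calC(N \otimes_{A'} Y,U^*).
\]
Each $Y_i$ is a projective generator, so $N \mapsto N \otimes_{A'} Y$ is the functor $\calC^{\boxtimes k} \to \calC$ induced by the tensor product. This functor is exact \cite[Prop.~1.11.2]{EGNO}. Hence $\rmV(\bS)^*$ is injective, and $\rmV(\bS)$ is projective.

For (ii), we may assume that $\Sigma^\#$ is connected. Sliding coupons over the handle shows that $\rmV(\bH)$ factors through $\HH_0$. We prove that it is onto and then compare dimensions.

Let $M$ be a connected cobordism from $\varnothing$ to $\Sigma$. By (V2), $\rmV(\bS^\#)$ is spanned by admissible blue graphs in the union of $M$ with the handle. After an isotopy, such a graph meets the handle in parallel strands, at least one of which is projective. By (V1) we can fuse them into one strand with projective label $Q$. Since $\id_Q$ is a finite sum of composites $Q \to G \to Q$, we can further replace the graph by a sum of graphs crossing the handle in a single strand labeled by $G$. Each of these defines a vector in the image of $\rmV(\bH)$.

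If $x$ and $y$ lie on the same component, then (V3) gives $\rmV(\bS)^* \cong \calC(G^* \otimes G \otimes U,\one)$ for some $U$, and $\rmV(\bS^\#)^* \cong \calC(\coend \otimes U,\one)$. The dual of $\HH_0(\rmV(\bS))$ consists of the morphisms which equalize $f^* \otimes \id_G$ and $\id_{G^*} \otimes f$ for all $f \in A$. As $\coend$ is the quotient of $G^* \otimes G$ by these relations \cite[Sec.~5.1]{KL01}, the dimensions agree.

If $x$ and $y$ lie on different components, then (V3) and the modified trace give
\[
 \rmV(\bS) \cong \calC(U,G)^* \otimes \calC(G \otimes U',\one)^* \cong \calC(G,U) \otimes \calC(G \otimes U',\one)^*
\]
for some $U$ and $U'$. The functor $X \mapsto \calC(X \otimes U',\one)^*$ is right exact, so
\[
 \HH_0(\rmV(\bS)) \cong \calC(G,U) \otimes_A \calC(G \otimes U',\one)^* \cong \calC(U \otimes U',\one)^*.
\]
By (V3), this has the same dimension as $\rmV(\bS^\#)$.
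\end{proof}

\subsection{Proof of results from Section~\ref{S:higher}}\label{A:horizontal}

\begin{proof}[Proof of Lemma~\ref{L:horizontal}]
We first compare the manifolds and graphs on the two sides of \eqref{E:interchange}. After absorbing collars, they agree outside a neighborhood of the common wall and of the handles. For each element of $I_1$, this neighborhood is on both sides a solid of revolution, whose axis is the $G$-labeled edge. On both sides its quotient by rotations is a disc, whose boundary consists of the following six arcs, in this order: the frontier with the rest of $M_1$, a part of $\hat\Sigma_1$, the axis, a part of $\hat\Sigma_2$, the frontier with the rest of $M_2$, and a part of $\hat\Sigma'_{12}$. Identifying the two discs gives a diffeomorphism relative to the boundary. It preserves the axis and its framing, since it commutes with rotations.

Changing the defect of $\bM_{12}$ by an integer changes the defect of the left-hand side by the same integer. So there is exactly one choice for which \eqref{E:interchange} holds.

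Given three composable surfaces, the two ways of attaching handles give the same cobordism. They give the same Lagrangian on its target, because push-forward of Lagrangians is functorial. Both composites have defect zero, because the Lagrangian on the intermediate surface is the push-forward of the initial one, and the Maslov index vanishes when two of its arguments agree \cite[Ch.~IV]{T94}. Thus the morphisms $\bH$ are associative.

It follows that the two horizontal composites of three cobordisms satisfy the same equation of the form \eqref{E:interchange}, so their defects agree by uniqueness. The same argument applies to the two ways of composing a $2 \times 2$ array, and to disjoint unions.
\end{proof}

\end{document}
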